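\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\tp}{\tilde\partial}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\trn}{|\!|\!|}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}

\title[Stability of undamped plasma oscillations]{The one-species Vlasov-Maxwell-Boltzmann and Landau systems near oscillating Maxwellians in a periodic box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global classical solutions of the Vlasov-Maxwell-Boltzmann system near Maxwellians are known for two species in a periodic box (Guo, 2003) and for one species in the whole space (Duan, 2011). For one species in a periodic box the problem appears to have remained open, even for hard spheres. In this case the mean current and the mean electric field oscillate without damping, and the oscillation acts on the electromagnetic waves at the order where the usual energy method loses regularity. We solve the problem for all cutoff potentials $-3<\gamma\le1$ and for the Landau-Coulomb operator, with an arbitrary mean magnetic field. Small smooth perturbations give global solutions, which converge to an oscillating Maxwellian at the optimal rate of the linearized system.
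\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gas of electrons that collide with each other and move through a fixed uniform background of ions is described by
\begin{equation}\label{VM}
\begin{aligned}
&\pa_tF+v\cdot\nabla_xF+(E+v\times B)\cdot\nabla_vF=Q(F,F),\\
&\pa_tE-\nabla_x\times B=-\int_{\R^3}vF\,dv,\qquad \pa_tB+\nabla_x\times E=0,\\
&\nabla_x\cdot E=\int_{\R^3}F\,dv-1,\qquad \nabla_x\cdot B=0.
\end{aligned}
\end{equation}
Here $F(t,x,v)\ge0$ is the density of electrons with velocity $v\in\R^3$ at a point $x$ of a flat torus $\T^3$ with arbitrary periods. The measure $dx$ is normalized to have total mass one. The speed of light and the plasma frequency equal one, and the sign of the charge is absorbed in $[E,B]$. The initial data $[F_0,E_0,B_0]$ are always assumed to satisfy the last line of \eqref{VM}.

We consider two collision operators.
\begin{itemize}
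\item[(B)] The cutoff Boltzmann operator
\[
Q(G,F)=\int_{\R^3\times\mathbb{S}^2}\mathbf{B}\,\{G'_*F'-G_*F\}\,d\omega dv_*,\qquad
\mathbf{B}=|v-v_*|^\gamma\,\mathbf{b}\Big(\frac{\omega\cdot(v-v_*)}{|v-v_*|}\Big).
\]
Here $-3<\gamma\le1$, $\mathbf b$ is even, and $0<\mathbf{b}(y)\le C|y|$ for $y\neq0$. Stars and primes denote evaluation at $v_*$, $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$.
\item[(L)] The Landau-Coulomb operator, for which we set $\gamma=-3$:
\[
Q(G,F)=\nabla_v\cdot\big\{(\Phi*G)\nabla_vF-(\Phi*\nabla_vG)F\big\},\qquad
\Phi(y)=\frac{c_L}{|y|}\Big(I-\frac{y\otimes y}{|y|^2}\Big),\quad c_L>0.
\]
\end{itemize}

The mean magnetic field $\bar B=\int B\,dx$ is conserved. Write
\[
M_{u,\theta}(v)=(2\pi\theta)^{-3/2}\exp\Big(-\frac{|v-u|^2}{2\theta}\Big),\qquad\mu=M_{0,1}.
\]
Collisions within a single species exert no friction on the current. As a result, $[M_{u(t),\theta},\bar E(t),\bar B]$ is an exact solution of \eqref{VM} whenever
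\begin{equation}\label{osc}
\frac{d}{dt}(u,\bar E)=\mathsf A(u,\bar E):=(\bar E+u\times\bar B,\,-u).
\end{equation}
The matrix $\mathsf A$ is skew-symmetric and invertible, so nonzero solutions of \eqref{osc} oscillate forever. These are the classical uniform plasma oscillations. We call the corresponding solutions of \eqref{VM} \emph{oscillating Maxwellians}. They occur in every neighborhood of $[\mu,0,\bar B]$. A global existence theorem near this equilibrium must therefore deal with solutions that do not decay.

\begin{theorem}\label{thm.mr}
Let $Q$ be given by {\rm(B)} or {\rm(L)}. Let $\bar B\in\R^3$, let $N\ge13$ be an integer, and let $0<q\ll1$. Assume $F_0=\mu+\sqrt\mu\,g_0\ge0$ and $\int B_0\,dx=\bar B$. If
\[
\epsilon'=\sum_{|\alpha|+|\beta|\le N}\big\|\exp(2q\la v\ra^2)\,\pa_x^\alpha\pa_v^\beta g_0\big\|_{L^2}+\|(E_0,B_0-\bar B)\|_{H^N}
\]
is small enough, then \eqref{VM} has a global classical solution with $F\ge0$. It is unique in the class described in Section \ref{sec.diff}. Moreover, there is an oscillating Maxwellian $[M_{u_\infty(t),\theta_\infty},\bar E_\infty(t),\bar B]$ such that
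\[
\|F(t)-M_{u_\infty(t),\theta_\infty}\|_{L^2}+\|(E(t)-\bar E_\infty(t),B(t)-\bar B)\|_{L^2}\le C\epsilon'(1+t)^{-N}.
\]
\end{theorem}

Theorems \ref{Th1} and \ref{Th2} below are more precise. They allow any temperature, and they measure the perturbation separately from the amplitude of the oscillation. In particular, every oscillating Maxwellian of small amplitude is nonlinearly stable.

The main new tool is a Lyapunov functional whose dissipation controls the field with a loss of only half a derivative. We combine it with weighted energy estimates in which each velocity derivative costs a fixed power of time.

Section 2 discusses earlier work, explains the difficulty, and states the full results. Section 3 derives them from a few lemmas. The longer proofs of these lemmas are in the appendix.

\section{Main results}

We first pass to a velocity variable that follows the oscillation. Set
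\[
u(t)=\iint vF\,dvdx,\qquad 3s(t)^2=\iint|v-u(t)|^2F\,dvdx,\qquad\bar E(t)=\int E\,dx,
\]
with $s>0$, and define $[f,e,h]$ by
\begin{equation}\label{frame}
s^3F(t,x,v)=\mu(\xi)+\sqrt{\mu(\xi)}\,f(t,x,\xi),\quad v=u+s\xi,\quad E=\bar E+e,\quad B=\bar B+h.
\end{equation}
From now on $\mu=\mu(\xi)$. As usual,
\[
\Gamma(g_1,g_2)=\mu^{-1/2}Q(\sqrt\mu g_1,\sqrt\mu g_2),\qquad Lg=-\Gamma(\sqrt\mu,g)-\Gamma(g,\sqrt\mu).
\]
The orthogonal projection in $L^2_\xi$ onto the null space of $L$ is written
\[
\PP f=\{a+b\cdot\xi+c(|\xi|^2-3)\}\sqrt\mu .
\]
Put $\Omega=(\xi\times\bar B)\cdot\nabla_\xi$, $J=au+sb$, and
\begin{gather*}
r=\int(ae+J\times h)\,dx,\qquad \varsigma=\frac13\int b\cdot(e+u\times h)\,dx,\\
\bar W=-s^{-1}(r+\varsigma\xi),\qquad W=s^{-1}(e+v\times h)+\bar W.
\end{gather*}
Integrating the kinetic equation against $v$ and $|v-u|^2$, and Amp\`ere's law over $\T^3$, gives
\begin{equation}\label{mod}
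\frac d{dt}(u,\bar E)=\mathsf A(u,\bar E)+(r,0),\qquad s'=\varsigma.
\end{equation}
Hence $G=\mu+\sqrt\mu f$ satisfies
\begin{equation}\label{G}
\pa_tG+v\cdot\nabla_xG+\Omega G+\nabla_\xi\cdot(WG)=s^\gamma Q(G,G),
\end{equation}
and the system becomes
\begin{equation}\label{f}
\begin{cases}
\pa_tf+(u+s\xi)\cdot\nabla_xf+\Omega f+s^\gamma Lf=s^{-1}(e+u\times h)\cdot\xi\sqrt\mu+\CN,\\
\pa_te-\nabla_x\times h=-sb-au,\qquad\pa_th+\nabla_x\times e=0,
\end{cases}
\end{equation}
where
\begin{equation}\label{N}
\CN=s^\gamma\Gamma(f,f)-\Big(\nabla_\xi-\frac\xi2\Big)\cdot\big(Wf+\bar W\sqrt\mu\big).
\end{equation}
The constraints are
\begin{equation}\label{con}
\nabla_x\cdot e=a,\qquad\nabla_x\cdot h=0,\qquad\int(a,b,c,e,h)\,dx=0.
\end{equation}

\subsection{Existing approaches}
For two species of hard spheres, global solutions near Maxwellians were constructed by Guo \cite{Guo-VMB} on $\T^3$ and by Strain \cite{Strain} on $\R^3$. Their decay was studied in \cite{SG06,DS}. In the whole space, Landau collisions were treated by Duan \cite{Duan-VML}, and very soft cutoff potentials by Duan, Lei, Yang and Zhao \cite{DLYZ}. On the torus, Cao, Deng and Li \cite{CDL} treat perturbations with polynomial tails for the two-species Landau and non-cutoff systems. In all these works the friction between the species damps the mean current.

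For one species, the known results are set in the whole space. Duan \cite{Duan-one} treated hard spheres, and Lei and Zhao \cite{LZ} treated cutoff soft potentials. Liu, Xu and Zhou \cite{LXZ} recently treated non-cutoff soft potentials. In $\R^3$ a uniform oscillation has infinite energy, so it does not occur among the perturbations considered there. We know of no corresponding result for \eqref{VM} on $\T^3$.

\subsection{Difficulties caused by the oscillation}\label{sec.diff}
Without the magnetic perturbation, an accelerated change of frame would remove the oscillation. The Maxwell equations do not have this invariance. If $\CN=0$ and $s$ is constant, then \eqref{f} gives
\begin{equation}\label{bad}
\frac12\frac d{dt}\big(s^2\|f\|_{L^2}^2+\|(e,h)\|_{L^2}^2\big)+s^{2+\gamma}(Lf,f)=\int\{sb\cdot(u\times h)-a\,u\cdot e\}\,dx,
\end{equation}
and the same identity holds for each $x$-derivative. There are three difficulties.
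\begin{itemize}
\item The dissipation of the usual $H^N$ energy method controls the field only in $H^{N-1}$, cf.\ \cite{Duan-one,DS}. It cannot absorb the right side of \eqref{bad} at order $N$, however small $u$ is. Since $u$ does not decay, Gronwall's inequality gives exponential growth. Subtracting $u\cdot\int e\times h\,dx$ from the energy only replaces the right side by $-u'\cdot\int e\times h\,dx$.
\item The conservation laws do not determine the limit state, because the energy is shared between heat and oscillation. This is why $s$ depends on time in \eqref{frame}.
\item The force terms in \eqref{N} grow with $\xi$, while for soft potentials the dissipation of $L$ degenerates at large $\xi$.
\end{itemize}

We use the following notation.
\begin{itemize}
\item $C$ and $\lambda$ are generic large and small positive constants, and $A\lesssim B$ means $A\le CB$. We set $\la\xi\ra=(1+|\xi|^2)^{1/2}$, $\chi=\la\xi\ra^{-2}$ and $\pa^\alpha_\beta=\pa_x^\alpha\pa_\xi^\beta$.
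\item $\la\cdot,\cdot\ra$ and $|\cdot|_2$ are the inner product and norm of $L^2_\xi$. For $L^2_{x,\xi}$ or $L^2_x$ we write $(\cdot,\cdot)$ and $\|\cdot\|$.
\item In case (B), $|g|_\nu=|\la\xi\ra^{\gamma/2}g|_2$. In case (L), $\sigma=\Phi*\mu$ and
\[
|g|_\nu^2=\int\{\sigma(\nabla g,\nabla\bar g)+\la\xi\ra^{-1}|g|^2\}\,d\xi.
\]
By \cite{Guo-L}, $\sigma(y,y)\sim\la\xi\ra^{-3}(|y|^2+|\xi\times y|^2)$. In both cases $|g|_\nu\gtrsim|\la\xi\ra^{-3/2}g|_2$.
\item $|g|_*=|g|_\nu+|g|_2$. The $L^2_x$ norms of $|g|_\nu$ and $|g|_*$ are $\|g\|_\nu$ and $\|g\|_*$.
\end{itemize}
For constants $0<\vartheta\le1\le\tau_0$, to be fixed in Section \ref{sec.ap}, set
\[
\tau=\tau_0+\vartheta t,\qquad w=\exp\Big(\frac q2(1+\tau^{-1/3})\la\xi\ra^2\Big),\qquad\tp^\alpha_\beta=\tau^{-|\alpha|-3|\beta|}\pa^\alpha_\beta,
\]
and $\trn g\trn^2=\|g\|_\nu^2+\tau^{-4/3}\|\la\xi\ra g\|^2$. Define
\begin{gather*}
Y^2=\sum_{|\alpha|\le N}\|\tp^\alpha(f,e,h)\|^2,\\
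H^2=\sum_{|\alpha|+|\beta|\le N}\frac{|\beta|!}{\beta!}\|w\tp^\alpha_\beta f\|^2,\qquad
D^2=\sum_{|\alpha|+|\beta|\le N}\trn w\tp^\alpha_\beta f\trn^2 .
\end{gather*}
By a \emph{solution} we mean a solution of \eqref{mod} and \eqref{f}--\eqref{con} such that $w\pa^\alpha_\beta f\in C_tL^2$ for $|\alpha|+|\beta|\le N$, $(e,h)\in C_tH^N$, and $D\in L^2_{\rm loc}$.

\subsection{Main results and ideas}

\begin{theorem}\label{Th1}
Let $Q$ be given by {\rm(B)} or {\rm(L)}. There is $q_0>0$ with the following property. For every integer $N\ge13$, every $0<q\le q_0$ and every $R\ge1$, there are $u_*,\epsilon_0,C>0$ such that the following holds. Suppose that $F_0\ge0$ and that the initial data, written in the form \eqref{frame}, satisfy
\begin{itemize}
\item[(i)] $|\bar B|\le R$, $R^{-1}\le s_0\le R$ and $|(u_0,\bar E_0)|\le u_*/2$;
\item[(ii)] $\displaystyle\epsilon:=\sum_{|\alpha|+|\beta|\le N}\big\|\exp(q\la\xi\ra^2)\pa^\alpha_\beta f_0\big\|+\|(e_0,h_0)\|_{H^N}\le\epsilon_0$.
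\end{itemize}
Then there is a unique global solution. It satisfies $F\ge0$ and, for all $t\ge0$,
\begin{gather*}
\|f(t)\|_{H^N_xL^2_\xi}+\|(e,h)(t)\|_{H^N}\le C\epsilon,\\
|(u,\bar E)(t)-\exp(t\mathsf A)(u_0,\bar E_0)|+|s(t)-s_0|\le C\epsilon^2.
\end{gather*}
\end{theorem}

The second theorem describes the behavior of this solution for large time.

\begin{theorem}\label{Th2}
The solution in Theorem \ref{Th1} has the following properties.
\begin{itemize}
\item[(1)] For $m=0,1,\dots,N$,
\[
\|f(t)\|_{H^m_xL^2_\xi}+\|(e,h)(t)\|_{H^m}\le C\epsilon(1+t)^{-(N-m)}.
\]
\item[(2)] For $|\alpha|+|\beta|\le N$,
\[
\|\exp(q\la\xi\ra^2/2)\pa^\alpha_\beta f(t)\|\le C\epsilon(1+t)^{|\alpha|+3|\beta|+1-N}.
\]
\item[(3)] There are $\theta_\infty>0$ and a solution $(u_\infty,\bar E_\infty)$ of \eqref{osc} such that
\[
|(u,\bar E)(t)-(u_\infty,\bar E_\infty)(t)|+|s(t)^2-\theta_\infty|\le C\epsilon^2(1+t)^{1-2N}.
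\]
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item If $|(u_0,\bar E_0)|>C\epsilon^2$, then (3) at $t=0$ shows that the limit oscillation is nonzero. Thus an open set of data produces solutions that converge to no stationary state.
\item The rate in (1) cannot be improved for the system linearized at $u=0$; see Remark \ref{rem.sharp}.
\item The constants depend on the torus and on $Q$. We make no claim about oscillations of large amplitude, and we have not tried to minimize $N$.
\end{itemize}
\end{remark}

The proof has two parts.

(i) The first part is linear. Since velocities are unbounded, a light wave with wave vector $k$ is in resonance with the particles for which $v\cdot k=\pm|k|$. It is damped at rate $|k|^{-1}$, whereas the usual energy method sees only $|k|^{-2}$. For hard spheres with $u=\bar B=0$, the rate $|k|^{-1}$ was found by Li, Yang and Zhong \cite{LYZ} through spectral analysis. We need a version that tolerates time-dependent coefficients, soft potentials and a quasilinear perturbation. We obtain it from an explicit functional. It pairs the waves with moments of $f$ supported near the resonant planes, and it contains a rescaled form of the averaging multiplier of Jabin, Lin and Tadmor \cite{JLT}; see also \cite{AL}. The field then loses half a derivative, and the moments of $f$ gain half a derivative. This is exactly enough to absorb the right side of \eqref{bad}.

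(ii) The second part closes the nonlinear estimates. The time-dependent Gaussian weight, which produces the second term of $\trn\cdot\trn$, is due to Duan, Yang and Zhao \cite{DYZ,DYZ-L}. From \cite{DLYZ} we use the technique of letting the weighted norms grow in time, at a rate that increases by a fixed amount with each velocity derivative; see also \cite{HK}. This is the role of the factor $\tau^{-3|\beta|}$. The resulting loss in the nonlinear terms is a power of $\tau$ independent of $N$, while part (i) gives the decay $\tau^{-N}$.

\section{Proofs of the main results}

\subsection{Preliminaries}
We quote one classical fact about the collision operators. The operator $L$ is symmetric, $L\PP=0$, and
\begin{equation}\label{gap}
\la Lg,g\ra\gtrsim|g-\PP g|_\nu^2,\qquad|\la Lg,\varphi\ra|\lesssim|g|_\nu|\varphi|_\nu .
\end{equation}
See \cite{Grad} for (B) with $\gamma\ge0$, \cite{Guo-soft} for (B) with $\gamma<0$, and \cite{Guo-L} for (L). The next lemma is a variant of the weighted estimates in \cite{SG08}. It is proved in Section \ref{sec.coll}.

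\begin{lemma}\label{lem.coll}
There is $q_0\in(0,\frac1{16}]$ such that the following hold uniformly for $w_p=\exp(p\la\xi\ra^2)$, $0\le p\le q_0$. First,
\begin{equation}\label{wL}
\la L\pa_\beta g,w_p^2\pa_\beta g\ra\ge\lambda|w_p\pa_\beta g|_\nu^2-C_\beta|g|_2^2 .
\end{equation}
Second, there are bilinear operators $\Gamma_{\beta_0}$, with $\Gamma_0=\Gamma$, such that
\[
\pa_\beta\Gamma(g_1,g_2)=\sum_{\beta_0+\beta_1+\beta_2=\beta}\frac{\beta!}{\beta_0!\beta_1!\beta_2!}\Gamma_{\beta_0}(\pa_{\beta_1}g_1,\pa_{\beta_2}g_2)
\]
and
\begin{multline}\label{tri}
|\la\Gamma_{\beta_0}(g_1,g_2),w_p^2\varphi\ra|\lesssim\Big\{|w_pg_1|_*|w_pg_2|_2+|w_pg_1|_2|w_pg_2|_*\\
+\min\big(|g_1|_{L^\infty}|g_2|_2,\,|g_1|_2|g_2|_{L^\infty}\big)\Big\}|w_p\varphi|_\nu .
\end{multline}
\end{lemma}

As in \cite{DYZ-L}, the two parts of the dissipation together control the energy, up to a power of time. Indeed, the cases $\la\xi\ra^3\le\tau^{4/5}$ and $\la\xi\ra^3\ge\tau^{4/5}$ show that $\tau^{-4/5}\le\la\xi\ra^{-3}+\tau^{-4/3}\la\xi\ra^2$. Therefore
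\begin{equation}\label{HD}
H\lesssim\tau^{2/5}D,\qquad\|w\tp^\alpha_\beta f\|_*\lesssim\tau^{2/5}D,\qquad\|\la\xi\ra w\tp^\alpha_\beta f\|\le\tau^{2/3}D.
\end{equation}

For $0<\delta\le1$, let $A_j$ be the Fourier multiplier in $\xi$ with symbol $\delta\eta_j/\la\delta\eta\ra$, and put
\[
T_j=\chi A_j\chi,\qquad T=(T_1,T_2,T_3).
\]
Each $T_j$ is self-adjoint. Since $A_j$ is bounded on $L^2$ and on $H^1$,
\begin{equation}\label{T}
|T_jg|_\nu+|\la\xi\ra T_jg|_2\lesssim|g|_\nu .
\end{equation}
If $V$ is a vector field in $\xi$ with affine coefficients, then
\begin{equation}\label{TV}
|\la[T_j,V]g,\varphi\ra|\lesssim|\chi g|_2|\chi\varphi|_2.
\end{equation}
To see this, note that $|V\chi|\lesssim\chi$, and that $[A_j,V]$ is a Fourier multiplier whose symbol is a combination of the bounded functions $\eta_l\pa_{\eta_m}(\delta\eta_j/\la\delta\eta\ra)$.

\subsection{Some a priori estimates}\label{sec.ap}
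In this subsection we consider a solution on a time interval on which
\begin{equation}\label{ass}
|u|\le2,\qquad(4R)^{-1}\le s\le4R,\qquad Y\le1.
\end{equation}
Constants may depend on $N,q,R,Q$ and $\T^3$, but not on $\tau_0$ or $t$.

For $k$ in the dual lattice, write $\hat U=(\hat f,\hat e,\hat h)(t,k)$ and $|\hat U|^2=|\hat f|_2^2+|\hat e|^2+|\hat h|^2$. Set $n=k/|k|$ for $k\ne0$, and $n=0$ for $k=0$. The key estimate is the following. It holds for an arbitrary source $\CN$ and is proved in Section \ref{sec.lin}.

\begin{lemma}\label{lem.lin}
There are $u_*,\delta\in(0,1]$, constants $K_1,K_2>0$, and Hermitian forms $\CL_k$, depending on $s$ but not on $u$, such that $\CL_k(\hat U)\sim|\hat U|^2$ uniformly in $k$ and $s$. If \eqref{f} and \eqref{con} hold and $|u|\le u_*$, then
\begin{multline}\label{lin}
\frac d{dt}\CL_k(\hat U)+\lambda\Big(|\hat f|_\nu^2+\frac{|\hat e|^2+|\hat h|^2}{\la k\ra}\Big)\\
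\le2\RE\big\la\hat\CN,(K_1s^2+K_2\,n\cdot T)\hat f\big\ra+C|\chi\hat\CN|_{H^{-1}_\xi}|\hat U|+C|s'||\hat U|^2.
\end{multline}
\end{lemma}

Fix this $\delta$, and let $\mathbf T$ be the operator that acts as $n\cdot T$ on the $k$-th Fourier coefficient. We isolate the quasilinear part of $\CN$ by writing
\[
\tp^\alpha_\beta\CN=-W\cdot\nabla_\xi\tp^\alpha_\beta f+\CN^\alpha_\beta .
\]
The next lemma is proved in Section \ref{sec.nl}.

\begin{lemma}\label{lem.nl}
Let $|\alpha|+|\beta|\le N$, and let $\tilde w$ be either $1$ or $w$. Then
\begin{align}
|(\CN^\alpha_\beta,\tilde w^2\varphi)|&\lesssim\{\tau^9(H+Y)D+Y^2\}\trn\tilde w\varphi\trn,\label{nl1}\\
|(W\cdot\nabla_\xi\tp^\alpha_\beta f,\tilde w^2\tp^\alpha_\beta f)|&\lesssim\tau^4YD^2,\label{nl2}\\
|(W\cdot\nabla_\xi\tp^\alpha f,\mathbf T\tp^\alpha f)|&\lesssim\tau^7YD^2.\label{nl3}
\end{align}
\end{lemma}

Our two energies are
\[
\CE=\sum_k(\tau^2+|k|^2)^N\CL_k(\hat U),\qquad\CH=\tau^{2N-2}H^2.
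\]
There are constants $c_\alpha>0$ such that
\begin{equation}\label{multi}
(\tau^2+|k|^2)^N=\tau^{2N}\sum_{|\alpha|\le N}c_\alpha(k/\tau)^{2\alpha}.
\end{equation}
In particular $\CE\sim\tau^{2N}Y^2$.

\begin{lemma}\label{lem.E}
If $\vartheta$ is small enough and $|u|\le u_*$, then
\begin{equation}\label{dE}
\frac{d\CE}{dt}\lesssim\tau^{-2}\CH+\tau^{2N+10}(H+Y)(D^2+Y^2).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{lin} by $(\tau^2+|k|^2)^N$ and sum over $k$. The logarithmic time derivative of this factor is
\[
\frac{2N\vartheta\tau}{\tau^2+|k|^2}\lesssim\vartheta\min(\tau^{-1},\la k\ra^{-1}).
\]
On the set $\la\xi\ra^3>\tau$ we have $w^2\ge\exp(q\tau^{2/3})$. Hence
\[
\tau^{-1}|\hat f|_2^2\lesssim|\hat f|_\nu^2+\exp(-q\tau^{2/3})|w\hat f|_2^2.
\]
For small $\vartheta$, the term produced by differentiating the factor is therefore absorbed by the dissipation in \eqref{lin}, up to
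\[
C\tau^{2N}\exp(-q\tau^{2/3})H^2\lesssim\tau^{-2}\CH.
\]

By \eqref{multi}, Plancherel's theorem and $|s'|\lesssim Y^2$, the right side of \eqref{lin} contributes at most $C\tau^{2N}$ times
\[
\sum_{|\alpha|\le N}\Big\{|(\tp^\alpha\CN,\tp^\alpha f)|+|(\tp^\alpha\CN,\mathbf T\tp^\alpha f)|+\|\chi\tp^\alpha\CN\|_{L^2_xH^{-1}_\xi}Y\Big\}+Y^4.
\]
By Lemma \ref{lem.nl} and \eqref{T}, the first two terms are $\lesssim\tau^9(H+Y)D^2+Y^2D$. For the third, use \eqref{nl1} together with $\trn\chi\varphi\trn\lesssim\|\varphi\|_{L^2_xH^1_\xi}$, and integrate by parts in the term $W\cdot\nabla_\xi\tp^\alpha f$. This gives
\[
\|\chi\tp^\alpha\CN\|_{L^2_xH^{-1}_\xi}\lesssim\tau^9(H+Y)D+\tau^2Y^2.
\]
Now \eqref{dE} follows from $2YD\le Y^2+D^2$.
\end{proof}

Fix this $\vartheta$. Constants may depend on it from now on.

\begin{lemma}\label{lem.H}
If $\tau_0$ is large enough, then
\begin{equation}\label{dH}
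\frac{d\CH}{dt}+\lambda\tau^{2N-2}D^2\lesssim\tau^{-2}\CE+\tau^{2N+7}(H+Y)D^2.
\end{equation}
\end{lemma}

\begin{proof}
Apply $\tp^\alpha_\beta$ to the first equation of \eqref{f}, take the inner product with $\frac{|\beta|!}{\beta!}w^2\tp^\alpha_\beta f$, and sum over $|\alpha|+|\beta|\le N$. We treat the terms in turn.
\begin{itemize}
\item The time derivative of $\tau^{-|\alpha|-3|\beta|}$ has a favorable sign, and $\pa_tw=-\frac{q\vartheta}6\tau^{-4/3}\la\xi\ra^2w$. Together with \eqref{wL}, this gives $\lambda D^2-CY^2$ on the left side.
\item The operator $\Omega$ generates rotations in $\xi$. Rotations preserve the tensor norm $|w\nabla_\xi^jg|_2^2=\sum_{|\beta|=j}\frac{j!}{\beta!}|w\pa_\beta g|_2^2$. Hence $\Omega$ contributes nothing.
\item The operator $(u+s\xi)\cdot\nabla_x$ is skew-symmetric. Its commutator with $\tp^\alpha_\beta$ is $s\tau^{-2}\sum_i\beta_i\tp^{\alpha+1_i}_{\beta-1_i}$, where $1_i$ is the $i$-th unit multi-index. By \eqref{HD} it contributes at most $C\tau^{-2}H^2\lesssim\tau^{-1}D^2$.
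\item The commutator $\tp^\alpha_\beta Lf-L\tp^\alpha_\beta f$ is a combination of the terms
\[
\tau^{-3|\beta-\beta_2|}\big\{\Gamma_{\beta_0}(\pa_{\beta_1}\sqrt\mu,\tp^\alpha_{\beta_2}f)+\Gamma_{\beta_0}(\tp^\alpha_{\beta_2}f,\pa_{\beta_1}\sqrt\mu)\big\},\qquad|\beta_2|<|\beta|.
\]
By \eqref{tri} and \eqref{HD} it contributes at most $C\tau^{-3+2/5}D^2$.
\item The linear field term contributes at most $CYD$.
\item By \eqref{nl1} and \eqref{nl2}, $\CN$ contributes at most $C\tau^9(H+Y)D^2+CY^2D$.
\end{itemize}
For large $\tau_0$ we obtain
\begin{equation}\label{dH0}
\frac d{dt}H^2+\lambda D^2\lesssim Y^2+\tau^9(H+Y)D^2.
\end{equation}
Multiply this by $\tau^{2N-2}$. Since $\tau^{-1}H^2\lesssim\tau_0^{-1/5}D^2$, the term produced by differentiating $\tau^{2N-2}$ is also absorbed when $\tau_0$ is large.
\end{proof}

Fix this $\tau_0$, and allow later constants to depend on it. The last ingredient is local solvability, proved in Section \ref{sec.loc}.

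\begin{lemma}\label{lem.loc}
There are $\epsilon_1,t_*>0$ with the following property. Suppose that data at a time $t_0\ge0$ satisfy \eqref{con}, $F\ge0$, $|(u,\bar E)|\le1$, $(2R)^{-1}\le s\le2R$ and $\tau^{12}(H+Y)\le\epsilon_1$. Then there is a unique solution on $[t_0,t_0+t_*]$, and it satisfies $F\ge0$.
\end{lemma}

\subsection{The proof of Theorem \ref{Th1}}
Let $\mathcal F=\CE+\CH$. Then $\mathcal F(0)\lesssim\epsilon^2$. Since $N\ge13$,
\begin{equation}\label{small}
\tau^{12}(H+Y)\lesssim\tau^{13-N}\mathcal F^{1/2}\le\mathcal F^{1/2}.
\end{equation}
Consider an interval $[0,t_1]$ on which the solution exists and
\begin{equation}\label{boot}
\mathcal F\le\epsilon_2^2,\qquad|(u,\bar E)|\le u_*,\qquad(2R)^{-1}\le s\le2R.
\end{equation}
If $\epsilon_2$ is small, then \eqref{ass} and the hypotheses of Lemma \ref{lem.loc} hold on this interval. Adding \eqref{dE} and \eqref{dH} and using \eqref{small}, we find
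\[
\frac{d\mathcal F}{dt}+\lambda\tau^{2N-2}D^2\le C\tau^{-2}\mathcal F+C\epsilon_2\tau^{2N-2}(D^2+Y^2).
\]
Fix $\epsilon_2$ so that also $C\epsilon_2\le\lambda/2$. Since $\tau^{2N-2}Y^2\lesssim\tau^{-2}\mathcal F$ and $\tau^{-2}$ is integrable, Gronwall's inequality gives
\begin{equation}\label{final}
\mathcal F(t)+\int_0^t\tau^{2N-2}D^2\,dt'\le C\epsilon^2 .
\end{equation}
Consequently
\begin{equation}\label{rs}
|r|+|\varsigma|\lesssim Y^2\lesssim\epsilon^2(1+t)^{-2N}.
\end{equation}
As $\exp(t\mathsf A)$ is an isometry, \eqref{mod} yields
\[
|(u,\bar E)(t)-\exp(t\mathsf A)(u_0,\bar E_0)|+|s(t)-s_0|\le C\epsilon^2.
\]
None of these constants depends on $t_1$. For small $\epsilon_0$, all the inequalities in \eqref{boot} are thus strictly improved. By continuity and Lemma \ref{lem.loc}, the solution is global, unique and nonnegative, and \eqref{final} holds for all $t\ge0$. The $H^N$ bound follows from $(\tau^2+|k|^2)^N\ge\la k\ra^{2N}$. \qed

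\subsection{The proofs of Theorems \ref{Th2} and \ref{thm.mr}}
By \eqref{final}, $Y\lesssim\epsilon\tau^{-N}$ and $H\lesssim\epsilon\tau^{1-N}$. These are statements (1) and (2). For (3), define
\begin{gather*}
(u_\infty,\bar E_\infty)(t)=\exp(t\mathsf A)\Big\{(u_0,\bar E_0)+\int_0^\infty\exp(-t'\mathsf A)(r(t'),0)\,dt'\Big\},\\
\sqrt{\theta_\infty}=s_0+\int_0^\infty\varsigma\,dt',
\end{gather*}
and use \eqref{mod} and \eqref{rs}. This proves Theorem \ref{Th2}.

In the setting of Theorem \ref{thm.mr}, we have $|u_0|+|\bar E_0|+|s_0-1|\lesssim\epsilon'$. With $v=u_0+s_0\xi$,
\[
f_0(x,\xi)=\frac{s_0^3\mu(v)-\mu(\xi)}{\sqrt{\mu(\xi)}}+s_0^3\sqrt{\frac{\mu(v)}{\mu(\xi)}}\;g_0(x,v).
\]
Since $q\le\frac1{16}$, the first term is $O(\epsilon')$ in the norm of Theorem \ref{Th1}(ii). For small $\epsilon'$, the factor in front of $g_0$ and its derivatives up to order $N$ are $\lesssim\exp(2q\la v\ra^2-q\la\xi\ra^2)$. Hence $\epsilon\lesssim\epsilon'$, and Theorems \ref{Th1} and \ref{Th2} apply. Finally,
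\[
\|F-M_{u_\infty,\theta_\infty}\|_{L^2}\lesssim\|f\|+|u-u_\infty|+|s^2-\theta_\infty|,
\]
which gives the stated rate. \qed

\section{Appendix}

\subsection{The proof of Lemma \ref{lem.lin}}\label{sec.lin}
For $k=0$ we have $\PP\hat f=0$ and $\hat e=\hat h=0$. Then \eqref{lin} follows from \eqref{gap}, with $\CL_0=K_1s^2|\hat f|_2^2$.

Let $k\ne0$ and $\kappa=|k|$. Note that $\kappa$ is bounded below. We drop the hats. For $y\in\mathbb C^3$ we write $y_n=n\cdot y$ and $y_\perp=y-y_nn$. In this subsection an overline denotes complex conjugation, except in $\bar B$. Put
\[
z^2=|e|^2+|h|^2,\qquad d=|f-\PP f|_\nu,\qquad X=|\la\delta\nabla_\xi\ra^{-3/2}\chi f|_2 .
\]
For every Schwartz function $\varphi$,
\begin{equation}\label{X}
|\la f,\varphi\ra|\le X\,|(1-\delta^2\Delta_\xi)(\chi^{-1}\varphi)|_2 .
\end{equation}
In Steps 1--4, $s$ is constant, and a dot denotes the derivative along the system with $u=0$ and $\CN=0$:
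\begin{equation}\label{sys0}
\begin{gathered}
\dot f=-i\kappa s\xi_nf-\Omega f-s^\gamma Lf+s^{-1}e\cdot\xi\sqrt\mu,\\
\dot e=i\kappa\,n\times h-sb,\qquad\dot h=-i\kappa\,n\times e,\qquad i\kappa e_n=a,\qquad h_n=0.
\end{gathered}
\end{equation}
By \eqref{gap}, the basic energy $I_0=s^2|f|_2^2+z^2$ satisfies $\dot I_0\le-\lambda d^2$.

\medskip\noindent{\bf Step 1. Dissipation with the loss of one derivative.}
This step follows the usual construction of interaction functionals, cf.\ \cite{Duan-one,DS}. The functions
\[
\varphi_b=\big(\xi_n\xi-\tfrac13|\xi|^2n\big)\sqrt\mu,\qquad\varphi_c=(|\xi|^2-5)\xi_n\sqrt\mu
\]
are orthogonal to the null space of $L$, and $\Omega$ preserves this null space. So $m_b=\la f,\varphi_b\ra$ and $m_c=\la f,\varphi_c\ra$ are $O(d)$. Taking moments in \eqref{sys0} gives
\begin{gather*}
\dot a=-i\kappa sb_n,\qquad\dot c=-\tfrac13i\kappa sb_n+O(\kappa d),\\
\dot b=-i\kappa s(a+2c)n+b\times\bar B+s^{-1}e+O(\kappa d),\\
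\dot m_b=-i\kappa s\big(b+\tfrac13b_nn\big)+O(\kappa d),\qquad\dot m_c=-10i\kappa sc+O(\kappa d).
\end{gather*}
Define
\begin{align*}
I_{bc}&=\kappa^{-1}\IM(m_b\cdot\overline b+m_c\overline c),&I_a&=\kappa^{-1}\IM(b_n\overline a),\\
I_e&=-\kappa^{-2}\RE(b\cdot\overline{e_\perp}),&I_h&=-\kappa^{-3}\IM(e\cdot\overline{n\times h}).
\end{align*}
With $\rho=|b|+|c|+d$, the equations above imply
\begin{align}
\dot I_{bc}&\le-s(|b|^2+|c|^2)+Cd\,(|a|+\rho+z/\kappa),\notag\\
\dot I_a&\le-s|a|^2+C\rho(|a|+\rho),\notag\\
\dot I_e&\le-s^{-1}\kappa^{-2}|e_\perp|^2+C\rho(z/\kappa+\rho),\notag\\
\dot I_h&\le\kappa^{-2}(|e_\perp|^2-|h|^2)+C\kappa^{-3}|b|z.\label{Ih}
\end{align}
In the second line we dropped the term $-s^{-1}\kappa^{-2}|a|^2$, which comes from $e_n=-ia/\kappa$.

Since $|e_n|\lesssim|a|$, the form $I'=I_a+I_e+(8R)^{-1}I_h$ satisfies
\[
\dot I'\le-\lambda(|a|^2+z^2/\kappa^2)+C\rho^2.
\]
Add to $I_{bc}$ a small multiple of $I'$, and then a large multiple of $I_0$. The result is a form $I_1$ with
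\begin{equation}\label{I1}
\dot I_1\le-\lambda\mathcal P,\qquad\mathcal P:=|f|_\nu^2+z^2/\kappa^2.
\end{equation}

In Steps 2--4, the constants $C_1,C_2,c_0$ do not depend on $\delta$, while $C_\delta$ may.

\medskip\noindent{\bf Step 2. Velocity averaging.}
Let $I_2=\la n\cdot Tf,f\ra$. The symbol $p(\eta)=\delta\eta_n/\la\delta\eta\ra$ of $n\cdot A$ satisfies
\[
n\cdot\nabla p=\delta\,\frac{1+\delta^2|\eta_\perp|^2}{\la\delta\eta\ra^3}\ge\delta\la\delta\eta\ra^{-3},\qquad\la\delta\eta\ra^{3/2}|p(\eta)|\le\delta\la\eta\ra^2 .
\]
The commutator $[n\cdot A,\xi_n]$ has symbol $-i\,n\cdot\nabla p$. By the first inequality, the transport term contributes to $\dot I_2$ the amount
\[
-i\kappa s\la[n\cdot A,\xi_n]\chi f,\chi f\ra\le-s\delta\kappa X^2.
\]
By the second inequality, the field term contributes
\[
2s^{-1}\RE\la n\cdot A(\chi\,e\cdot\xi\sqrt\mu),\chi f\ra\le C\delta zX,
\]
with $C$ independent of $\delta$. By \eqref{gap}, \eqref{T} and \eqref{TV}, the terms with $L$ and $\Omega$ are $O(|f|_\nu^2)$. Hence
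\begin{equation}\label{I2}
\dot I_2\le-\frac s2\,\delta\kappa X^2+C_1\delta\,\frac{z^2}\kappa+C|f|_\nu^2 .
\end{equation}

\medskip\noindent{\bf Step 3. The resonant particles.}
The wave amplitudes $Z_\pm=\frac12(e_\perp\mp n\times h)$ satisfy
\[
\dot Z_\pm=\mp i\kappa Z_\pm-\tfrac s2b_\perp,\qquad Z_++Z_-=e_\perp .
\]
Fix an even function $0\le\psi\in C_c^\infty(-1,1)$ with integral one, and set
\[
\varphi_\pm=\frac1\delta\,\psi\Big(\frac{s\xi_n\mp1}\delta\Big)\xi_\perp\sqrt\mu,\qquad I_r=-\frac1\kappa\sum_\pm\RE\big(\la f,\varphi_\pm\ra\cdot\overline{Z_\pm}\big).
\]
Integrating first in $\xi_\perp$, we find $s^{-1}\la e\cdot\xi\sqrt\mu,\varphi_\pm\ra=c_\delta e_\perp$ for both signs, where
\[
c_\delta=\frac1{s^2\sqrt{2\pi}}\int\psi(y)\exp\Big(-\frac{(1+\delta y)^2}{2s^2}\Big)dy\ge c_0>0.
\]
Therefore
\[
\dot I_r\le-\frac{c_0}\kappa|e_\perp|^2+\sum_\pm\big|\la f,(s\xi_n\mp1)\varphi_\pm\ra\big|\,|Z_\pm|+\frac{C_\delta}\kappa|f|_\nu(z+|f|_\nu).
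\]
The function $(s\xi_n\mp1)\varphi_\pm$ equals $y\psi(y)\xi_\perp\sqrt\mu$, with $y=(s\xi_n\mp1)/\delta$. It is supported in a slab of width $O(\delta)$. It and its derivatives $(\delta\nabla_\xi)^j$, $j\le2$, are bounded by a fixed Gaussian. By \eqref{X}, the middle term is thus at most $C_2\delta^{1/2}Xz$.

Let $I_3=I_r+\frac{c_0}2\kappa I_h$. Using \eqref{Ih} and $|e_n|\lesssim|f|_\nu$, we get
\begin{equation}\label{I3}
\dot I_3\le-\frac{c_0}2\frac{z^2}\kappa+C_2\delta^{1/2}Xz+C_\delta\mathcal P\le-\frac{c_0}4\frac{z^2}\kappa+\frac{C_2^2}{c_0}\,\delta\kappa X^2+C_\delta\mathcal P.
\end{equation}

\medskip\noindent{\bf Step 4. The choice of constants.}
First choose $K_2$ with $K_2/(8R)\ge1+C_2^2/c_0$. Next fix $\delta$ with $K_2C_1\delta\le c_0/8$. By \eqref{I2} and \eqref{I3},
\[
\dot I_3+K_2\dot I_2\le-\frac{c_0}8\frac{z^2}\kappa-\delta\kappa X^2+C\mathcal P.
\]
Add a large multiple of $I_1$ to absorb $C\mathcal P$. Finally add a large multiple of $I_0$, so that the sum $\CL_k$ is equivalent to $|U|^2$. Then
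\begin{equation}\label{sharp}
\dot\CL_k\le-\lambda\big(|f|_\nu^2+\kappa X^2+z^2/\kappa\big).
\end{equation}
All choices are independent of $k$ and $s$. By construction,
\[
\CL_k=K_1I_0+K_2I_2+\mathcal B_k,
\]
where $\mathcal B_k$ is a Hermitian form, with bounded coefficients, in $e$, $h$ and finitely many moments $\la f,\varphi\ra$. The functions $\varphi$ and their $s$-derivatives lie in a bounded subset of the Schwartz class.

\medskip\noindent{\bf Step 5. The oscillation and the source.}
For $u\ne0$, the right side of \eqref{sys0} acquires the additional term
\[
\big(-i\kappa u_nf+s^{-1}(u\times h)\cdot\xi\sqrt\mu,\ -au,\ 0\big).
\]
Since $\delta$ is now fixed, \eqref{X} shows that each moment of $f$ occurring below is $O(X)$. The terms of $\CL_k$ are of three kinds.
\begin{itemize}
\item Forms in $f$ alone, namely $|f|_2^2$, $I_2$, $I_a$ and $I_{bc}$. They are invariant under multiplication of $f$ by a phase, so $-i\kappa u_nf$ contributes nothing. Since $T$ preserves the Schwartz class, the remaining contribution is $O(|u|Xz)$.
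\item Products of a moment and a field with a coefficient $O(\kappa^{-1})$, namely $I_e$ and $I_r$. Their contribution is $O\big(|u|(Xz+z^2/\kappa+X^2/\kappa)\big)$.
\item Bounded forms in $(e,h)$, namely $z^2$, $I_h$ and $\kappa I_h$. Their contribution is $O(|u|Xz)$.
\end{itemize}
The total is at most $C|u|(\kappa X^2+z^2/\kappa)$. It is absorbed by the dissipation in \eqref{sharp} if $|u|\le u_*$ and $u_*$ is small.

The dependence of $s$ on time adds $O(|s'||U|^2)$. The source $\CN$ adds the first term on the right of \eqref{lin} through $K_1I_0+K_2I_2$, and the second term through $\mathcal B_k$. \qed

\begin{remark}\label{rem.sharp}
The rate $\kappa^{-1}$ is optimal. Take a solution of \eqref{sys0} with $f(0)=0$, so that $z(t)\le z(0)$. We have
\[
\frac d{dt}|f|_2^2\le-\lambda d^2+CXz,\qquad|f|_\nu\lesssim d+X.
\]
By \eqref{I2}, if first $K$ and then $\kappa$ is large, the nonnegative form $K|f|_2^2+I_2$ has derivative at most $-\lambda\kappa X^2+Cz^2/\kappa$. Thus $\int_0^t\kappa X^2\lesssim tz(0)^2/\kappa$. Since $|\frac d{dt}z^2|\lesssim Xz$, it follows that $z(t)\ge z(0)/2$ for $t\le\lambda\kappa$. So the linear flow from $H^N_x$ to $H^m_x$ decays no faster than $t^{-(N-m)}$.
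\end{remark}

\subsection{The proof of Lemma \ref{lem.coll}}\label{sec.coll}
Here we write $w$ for $w_p$. To prove \eqref{wL}, it suffices to show that
\begin{equation}\label{conj}
|\la Lg,w^2g\ra-\la L\phi,\phi\ra|\lesssim p|\phi|_\nu^2,\qquad\phi=wg.
\end{equation}
Indeed, apply \eqref{conj} to $\pa_\beta g$, use \eqref{gap}, and take $q_0$ small. Integration by parts gives $|\PP(w\pa_\beta g)|_\nu\lesssim|g|_2$, and \eqref{wL} follows. We will use the elementary bound
\begin{equation}\label{ratio}
\sqrt{\mu(y_1)\mu(y_2)}\,\Big|\frac{w(y_1)}{w(y_2)}-1\Big|\lesssim p\,\{\mu(y_1)\mu(y_2)\}^{1/4},\qquad0\le p\le\tfrac1{16}.
\end{equation}

\noindent{\bf Case (B).} Up to signs, the difference in \eqref{conj} is the sum of the integrals, with respect to $\mathbf B\,d\omega d\xi_*d\xi$, of
\[
\sqrt{\mu_*\mu_*'}\Big(\frac w{w'}-1\Big)\phi'\phi,\qquad\sqrt{\mu_*\mu'}\Big(\frac w{w_*'}-1\Big)\phi_*'\phi,\qquad\sqrt{\mu_*\mu}\Big(\frac w{w_*}-1\Big)\phi_*\phi.
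\]
Conservation of energy gives $ww_*=w'w_*'$, so \eqref{ratio} applies to each of them. By the Cauchy-Schwarz inequality and the symmetries of the measure, each integral is $\lesssim p\int\mathbf B\sqrt{\mu_*}\,|\phi|^2\lesssim p|\phi|_\nu^2$.

By translation invariance, the Leibniz formula holds with
\[
\Gamma_{\beta_0}(g_1,g_2)=\int\mathbf B\,\zeta_*\{g_{1*}'g_2'-g_{1*}g_2\}\,d\omega d\xi_*,\qquad\zeta=\pa_{\beta_0}\sqrt\mu .
\]
By the Cauchy-Schwarz inequality, the left side of \eqref{tri} is at most
\[
C|w\varphi|_\nu\Big(\int\mathbf B\,|\zeta_*|w^2\{|g_{1*}'g_2'|^2+|g_{1*}g_2|^2\}\,d\omega d\xi_*d\xi\Big)^{1/2}.
\]
Where $|\xi-\xi_*|\ge1$, use $w\le w'w_*'$ and $|\zeta_*|\lesssim1$. Where $|\xi-\xi_*|\le1$, use $|\zeta_*|w^2\lesssim1$. After the pre-post collisional change of variables, the last integral is
\[
\lesssim\iint(1+\la\xi\ra^\gamma+\la\xi_*\ra^\gamma)|(wg_1)_*|^2|wg_2|^2+\iint_{|\xi-\xi_*|\le1}|\xi-\xi_*|^\gamma|g_{1*}|^2|g_2|^2.
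\]
Since $\gamma>-3$, this proves \eqref{tri}. The argument bounds the gain and loss parts separately.

\medskip\noindent{\bf Case (L).} Let $\nabla^\pm=\nabla+(\frac12\pm2p)\xi$. Using $\Phi(y)y=0$ and integrating by parts, we have
\[
\la Lg,w^2g\ra=\int\sigma(\nabla^-\phi,\nabla^+\phi)\,d\xi-\iint\sqrt{\mu\mu_*}\,\frac w{w_*}\,\Phi(\xi-\xi_*)\big((\nabla^-\phi)_*,\nabla^+\phi\big)\,d\xi_*d\xi.
\]
Setting $p=0$ on the right, with $\phi$ fixed, gives $\la L\phi,\phi\ra$. The first integral differs from its value at $p=0$ by $-4p^2\int\sigma(\xi,\xi)\phi^2$. The second differs by $O(p)|\phi|_\nu^2$, by \eqref{ratio} and the local integrability of $\Phi$. This proves \eqref{conj}.

Next, set
\[
S_{\beta_0}=\{\Phi*(\zeta g_1)\}\nabla g_2-\{\Phi*(\zeta\nabla g_1)\}g_2,\qquad\zeta=\pa_{\beta_0}\sqrt\mu.
\]
Then $\Gamma(g_1,g_2)=(\nabla-\xi/2)\cdot S_0$, and the Leibniz formula holds with
\[
\Gamma_{\beta_0}(g_1,g_2)=\Big(\nabla-\frac\xi2\Big)\cdot S_{\beta_0}-\frac12\sum_i(\beta_0)_i\,(S_{\beta_0-1_i})_i .
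\]
After integration by parts, the pairing in \eqref{tri} is a sum of terms $\int wS_{\beta'}\cdot y\,d\xi$. Here $y$ is either $\nabla^+(w\varphi)$ or a constant vector times $w\varphi$, so that $\int\sigma(y,y)\lesssim|w\varphi|_\nu^2$. Similarly, $\int\sigma(w\nabla g_2,w\nabla g_2)\lesssim|wg_2|_\nu^2$.

We have $\Phi(\xi-\xi_*)(y,y)=c_L|(\xi-\xi_*)\times y|^2|\xi-\xi_*|^{-3}$. Treating $|\xi-\xi_*|\ge1$ and $|\xi-\xi_*|\le1$ separately gives the matrix inequality
\begin{equation}\label{Phi}
0\le\Phi(\xi-\xi_*)\lesssim(1+|\xi-\xi_*|^{-1})\la\xi_*\ra^5\sigma(\xi).
\end{equation}
The function $|\xi-\xi_*|^{-1}$ is locally square integrable, and $\zeta$ decays rapidly. So the Cauchy-Schwarz inequality yields
\[
\Big|\int wS_{\beta'}\cdot y\,d\xi\Big|\lesssim(|g_1|_2|wg_2|_\nu+|g_1|_\nu|wg_2|_2)|w\varphi|_\nu,
\]
which implies \eqref{tri}. \qed

\subsection{The proof of Lemma \ref{lem.nl}}\label{sec.nl}
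The scaled derivatives obey the Leibniz rule. When written in terms of them, the embedding $H^2\subset L^\infty$ costs a factor $\tau^2$ in $x$ and a factor $\tau^6$ in $\xi$. The quantities $W$ and $\nabla_\xi\cdot W-\frac12\xi\cdot W$ are polynomials in $\xi$ of degree at most one and two. Since $|r|+|\varsigma|\lesssim Y^2\le Y$, each of their coefficients $\omega(t,x)$ satisfies
\begin{equation}\label{omega}
\sum_{|\alpha|\le N}\|\tp^\alpha\omega\|\lesssim Y.
\end{equation}

\noindent{\bf Proof of \eqref{nl1}.} In each term of $\tp^\alpha_\beta\Gamma(f,f)$, one factor carries at most $N/2$ derivatives. Put this factor in $L^\infty_x$, and also in $L^\infty_\xi$ in the last term of \eqref{tri}. This is possible because $N/2+4\le N$. By \eqref{HD}, the contribution is
\[
\lesssim(\tau^{2+2/5}HD+\tau^8H^2)\|\tilde w\varphi\|_\nu\lesssim\tau^9HD\trn\tilde w\varphi\trn.
\]

The terms of $\CN^\alpha_\beta$ that come from $Wf$ are bounded pointwise by sums of
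\[
\tau^3\la\xi\ra^2|\tp^{\alpha_1}\omega|\,|\tp^{\alpha_2}_{\beta_2}f|,
\]
where $|\alpha_1|\le N$, $|\alpha_2|+|\beta_2|\le N$ and $|\alpha_1|+|\alpha_2|+|\beta_2|\le N+1$. At least one of the two factors can be put in $L^\infty_x$. By \eqref{omega} and \eqref{HD}, their contribution is $\lesssim\tau^{5+4/3}YD\trn\tilde w\varphi\trn$.

Finally, the term with $\bar W\sqrt\mu$ is $\sqrt\mu$ times a polynomial with coefficients $O(Y^2)$. It contributes at most $CY^2\|\tilde w\varphi\|_\nu$.

\medskip\noindent{\bf Proof of \eqref{nl2}.} Integrate by parts, and use $|\nabla_\xi\cdot(\tilde w^2W)|\lesssim\tau^2Y\la\xi\ra^2\tilde w^2$ together with \eqref{HD}.

\medskip\noindent{\bf Proof of \eqref{nl3}.} The operator $W\cdot\nabla_\xi$ is a finite sum of operators $\omega V$, where $\omega$ satisfies \eqref{omega} and $V$ is a fixed affine vector field in $\xi$. Write $\mathbf T=\sum_j\mathsf R_jT_j$, where $\mathsf R_j$ is the multiplier in $x$ with symbol $n_j(k)$. The operator $\mathbf T$ is real and self-adjoint. So, with $g=\tp^\alpha f$,
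\begin{gather*}
2(\omega Vg,\mathbf Tg)=([\mathbf T,\omega V]g,g)-(\omega(\operatorname{div}V)\mathbf Tg,g),\\
[\mathbf T,\omega V]=\sum_j\big\{[\mathsf R_j,\omega]T_jV+\omega\mathsf R_j[T_j,V]\big\}.
\end{gather*}
By \eqref{TV}, all terms except those containing $[\mathsf R_j,\omega]$ are $\lesssim\tau^2YH^2$.

On the dual lattice, $|n(k)-n(l)|\lesssim\la k-l\ra/\la l\ra$. Young's inequality for convolutions therefore gives
\[
\|[\mathsf R_j,\omega]T_jVg\|\lesssim\|\omega\|_{H^3}\|T_jVg\|_{H^{-1}_xL^2_\xi}\lesssim\tau^3Y\|\nabla_\xi g\|_{H^{-1}_xL^2_\xi}\lesssim\tau^6YH.
\]
In the last step, when $\alpha\ne0$, the norm $H^{-1}_x$ removes one $x$-derivative, so that at most $N$ derivatives of $f$ remain. The total is $\lesssim\tau^6YH^2\lesssim\tau^7YD^2$. \qed

\subsection{The proof of Lemma \ref{lem.loc}}\label{sec.loc}
\noindent{\bf Existence and uniqueness.} We iterate on $[t_0,t_0+t_*]$ with $t_*\le1$, starting from $[f,e,h]=0$ and constant $(u,\bar E,s)$. Given the $m$-th iterate, let $f^{m+1}$ solve
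\begin{multline*}
\pa_tf^{m+1}+\{v^m\cdot\nabla_x+\Omega+(s^m)^\gamma L\}f^{m+1}+(\nabla_\xi-\tfrac\xi2)\cdot(W^mf^{m+1})\\
=\big[s^{-1}(e+u\times h)\cdot\xi\sqrt\mu+s^\gamma\Gamma(f,f)-(\nabla_\xi-\tfrac\xi2)\cdot(\bar W\sqrt\mu)\big]^m.
\end{multline*}
The other unknowns solve the Maxwell equations with current $J^m$, and \eqref{mod} with its right side evaluated at the $m$-th iterate. All take the prescribed data at $t_0$.

To solve the linear kinetic equation, add the term $-\varepsilon\Delta_{x,\xi}f^{m+1}$. After conjugation by $w$, the associated bilinear form is bounded, and coercive modulo $L^2$, for the norm $\trn\cdot\trn+\|\nabla_{x,\xi}\cdot\|$. So Lions' theorem applies. The added term commutes with derivatives. Apart from a term of favorable sign, it contributes only $O(\varepsilon)\|\la\xi\ra w\tp^\alpha_\beta f^{m+1}\|^2$ to the energy estimates. We may thus let $\varepsilon\to0$.

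The proof of \eqref{dH0} does not use \eqref{con}. Here it gives
\[
\frac d{dt}H_{m+1}^2+\lambda D_{m+1}^2\lesssim H_{m+1}^2+Y_m^2+\tau^{18}H_m^2D_m^2+\tau^9Y_mD_{m+1}^2.
\]
The field part of $Y_{m+1}^2$ has derivative at most $CY_mY_{m+1}$. For small $\epsilon_1$ and $t_*$, induction shows that every iterate satisfies \eqref{ass} and
\[
\sup_t(H_m^2+Y_m^2)+\int D_m^2\,dt\le C(H+Y)^2(t_0).
\]

Let $\Delta_m$ be the quantity $\sup_t(H^2+Y^2+|(u,\bar E,s)|^2)+\int D^2dt$, computed for the difference of the iterates $m$ and $m-1$, with $N-1$ in place of $N$. In the equation for a difference, the differences of the transport coefficients multiply at most $N$ derivatives of an iterate and a factor $\la\xi\ra^2$. The same estimates therefore give
\[
\Delta_{m+1}\lesssim\{t_*+\tau^{18}(H+Y)^2(t_0)\}\Delta_m .
\]
Hence the iteration converges when $\epsilon_1$ and $t_*$ are small, and the limit inherits the bounds of order $N$. The same difference estimate, applied on short successive intervals, gives uniqueness.

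Each $w\pa^\alpha_\beta f$ solves a transport equation with locally Lipschitz coefficients of linear growth in $\xi$. Its source lies in the dual of $L^2_t(\trn\cdot\trn)$. Truncation in $\xi$ and Friedrichs' lemma then give continuity in time and justify the energy identities used above.

\medskip\noindent{\bf Constraints.} Equation \eqref{G} gives $\pa_ta+\nabla_x\cdot J=0$. So the Gauss laws and $\int(a,h)\,dx=0$ persist. By \eqref{G} and the definitions of $r$ and $\varsigma$, the means $(b^\circ,c^\circ,e^\circ)=\int(b,c,e)\,dx$ satisfy
\[
(b^\circ)'=b^\circ\times\bar B+s^{-1}(e^\circ-\varsigma b^\circ),\qquad(e^\circ)'=-sb^\circ,\qquad(c^\circ)'=-s^{-1}\big(\tfrac13r\cdot b^\circ+2\varsigma c^\circ\big).
\]
They therefore remain zero. Thus \eqref{con} holds, and \eqref{frame} defines a classical solution of \eqref{VM}.

\medskip\noindent{\bf Positivity.} In case (L), $Q(G,G)=(\Phi*G):\nabla^2_\xi G+8\pi c_LG^2$. By \eqref{Phi} and the smallness of $\sup_x|f|_2$, we have $\Phi*G\ge\sigma/2$. Since $G$ is bounded and tends to zero as $|\xi|\to\infty$, the maximum principle for \eqref{G} gives $G\ge0$.

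In case (B), let $G_-=\max(-G,0)$ and $g=G_-/\sqrt\mu\le|f|$. Let $Q^\pm$ be the gain and loss parts of $Q$. On the set $\{G<0\}$,
\[
-Q(G,G)\le Q^+(G_-,|G|)+Q^+(|G|,G_-)+Q^-(|G|,G_-).
\]
Apply \eqref{tri} to these parts separately, with the $L^\infty$ norm on $|G|/\sqrt\mu$. With constants depending on the time interval, we obtain
\[
\frac d{dt}\|wg\|^2+\lambda\|\la\xi\ra wg\|^2\lesssim\{\|wg\|_*+(1+D)\|wg\|\}\|wg\|_\nu .
\]
Since $\gamma\le1$, we have $\|wg\|_*^2\lesssim\|wg\|\,\|\la\xi\ra wg\|$. Hence $\frac d{dt}\|wg\|^2\lesssim(1+D^2)\|wg\|^2$. As $g(t_0)=0$, it follows that $g=0$. \qed

\end{document}
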